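\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf R}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\bw}{\mathbf w}
\newcommand{\bW}{\mathbf W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
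\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Instability and back flow for Prandtl layers]{Dynamic instability and back flow for Prandtl layers in the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Tollmien--Schlichting waves with a nonlinear critical layer on every smooth attached two-dimensional boundary layer, including the non-parallel Blasius layer. A force smaller than any given power of the viscosity $\nu$ then causes back flow within a time $O(\nu^{1/4}|\log\nu|)$. The wall shear exceeds Prandtl's scale by a power of $\nu$, and the velocity perturbation exceeds the conjectured saturation level $\nu^{1/8}$ by a power of $\nu$.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Navier--Stokes equations with small viscosity $\nu$ in the half-plane $\Omega=\R\times\R_+$:
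\begin{equation}\label{NS}
\left\{\begin{aligned}
&\p_t\bu+\bu\cdot\nabla\bu+\nabla p-\nu\Delta\bu=\mathbf f\quad\text{in }\Omega,\\
&\nabla\cdot\bu=0\quad\text{in }\Omega,\qquad \bu|_{y=0}=0 .
\end{aligned}\right.
\end{equation}
Prandtl's theory describes the flow near the wall by a profile in $Y=y/\sqrt\nu$, so that the wall shear $\p_yu_1|_{y=0}$ has size $\nu^{-1/2}$. Its basic steady solution is the Blasius layer, with stream function
\begin{equation}\label{Blasius}
\sqrt{\nu l(x)}\,f_B\Big(\frac{y}{\sqrt{\nu l(x)}}\Big),\qquad l(x)=x+x_0,\quad x_0>0,
\end{equation}
where $2f_B'''+f_Bf_B''=0$, $f_B(0)=f_B'(0)=0$ and $f_B'(\infty)=1$.

Guo, Wang and Zhang \cite{GWZ} proved that this layer is dynamically stable for the Prandtl equation against a class of monotone perturbations. Their key estimate is a positive lower bound on the wall shear, uniform in time. We ask whether the layer also stays attached under \eqref{NS}.

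Viscosity produces slowly growing Tollmien--Schlichting waves even on profiles that are stable for the Euler equations. The nonlinear results \cite{GN1,BG2} follow these waves only while their effect on the wall shear is $o(\nu^{-1/2})$. Bian and Grenier \cite{BG1} conjectured that the waves saturate at an amplitude which, in Prandtl's scaling, is $O(\nu^{1/8})$. We show that they can grow past this level and reverse the flow.

By a \emph{Prandtl layer} we mean a family of divergence-free fields on $[-t_0,t_0]\times\Omega$, vanishing on $y=0$, of the form
\begin{equation}\label{layer}
\bU^\nu=\bU^e(t,x,y)+\bU^b\big(t,x,y/\sqrt\nu\big).
\end{equation}
The profiles may depend on $\nu$. We require, uniformly in $\nu$ and for all $i,j,n$,
\begin{equation}\label{bounds}
(1+y)^j|\p_{t,x}^i\p_y^j\bU^e|+(1+Y)^n|\p_{t,x}^i\p_Y^j\bU^b|\le C_{ijn}.
\end{equation}
Let $\mathbf f^\nu$ be a force, possibly zero, for which $\bU^\nu$ solves \eqref{NS}. Put $U(x,Y)=U_1^e(0,x,0)+U_1^b(0,x,Y)$. The layer is \emph{attached at $x_*$} if, for some $c_0>0$ independent of $\nu$,
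\begin{equation}\label{att}
U(x_*,Y)\ge c_0\min(Y,1)\quad\text{for all }Y\ge0 .
\end{equation}
We assume no monotonicity, concavity, analyticity or spectral condition.

The Blasius layer on $0\le x\le X$ is an example: in \eqref{Blasius}, extend $l$ to a smooth positive function that is constant for large $|x|$. One may add any finite number of smooth Euler and Prandtl correctors, such as those of \cite{GI1}, after cutting off their stream functions outside a rectangle. Inside the rectangle, $\mathbf f^\nu$ is then of as high an order in $\nu$ as the expansion provides. Unsteady Prandtl expansions with smooth profiles are covered as well.

\subsection{Main Result}

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ with the following property. Let $\bU^\nu$ be a Prandtl layer attached at $x_*$. Then there is an interval $I$ around $x_*$, independent of $\nu$, such that for every $N$ and all sufficiently small $\nu$ there are a time $T_\nu=C_N\nu^{1/4}|\log\nu|$ and a smooth solution $\bu^\nu$ of \eqref{NS} on $[0,T_\nu]$, with force $\mathbf f^\nu+\mathbf F^\nu$, satisfying
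\begin{equation}\label{small}
\bu^\nu|_{t=0}=\bU^\nu|_{t=0},\qquad \|\mathbf F^\nu\|_{H^N((0,T_\nu)\times\Omega)}+\sup_{0\le t\le T_\nu}\|\mathbf F^\nu(t)\|_{H^N(\Omega)}\le\nu^N .
\end{equation}
The difference $\bu^\nu-\bU^\nu$ belongs to $C^\infty([0,T_\nu];H^\infty(\Omega))$, and the following hold.

(i) Back flow and unbounded wall shear: for each choice of sign,
\begin{equation}\label{back}
\Big|\big\{x\in I:\ \pm\p_yu_1^\nu(T_\nu,x,0)\ge\nu^{-\frac12-\delta}\big\}\Big|\longrightarrow\frac{|I|}2\quad\text{as }\nu\to0 .
\end{equation}

(ii) No saturation at the level $\nu^{1/8}$:
\begin{equation}\label{nosat}
\|\bu^\nu(T_\nu)-\bU^\nu(T_\nu)\|_{L^\infty(\Omega)}\ge\nu^{\frac18-\delta}.
\end{equation}
\end{theorem}

Thus the flow next to the wall is reversed on half of a fixed portion of the plate. The rescaled wall shear $\sqrt\nu\,\p_yu_1^\nu|_{y=0}$, which Prandtl's theory predicts to be bounded, diverges even in $L^1(I)$.

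The conjecture of \cite{BG1} concerns shear layers of unit thickness with viscosity $\nu'$, and predicts the amplitude $O(\nu'^{1/4})$. After rescaling, $\nu'=\sqrt\nu$. So (ii) shows that this bound fails for the class of perturbations used in \cite{BG2}. Our wave numbers are much larger than those of the lower neutral branch, and we make no claim about waves near that branch.

The theorem has two limitations. As in \cite[Theorem 1.1]{GN1} and \cite{BG2}, the perturbation is a force of size $\nu^N$; we do not prove the result for perturbations of the initial data alone. Also, the problem is posed in the half-plane, with no inflow boundary. The exponent $\delta$ is small and we do not compute it.

\subsection{Methodology of Proof}

We use a wave whose wave number, in boundary layer units, is $\al=\nu^{1/8}h^{-1/2}$, where $h$ is a small power of $\nu$. At heights $Y=\al\zeta$ it is governed by the lower deck equation of triple deck theory \cite{Sm}, with viscosity $h^2$. The limit $A$ of the rescaled velocity perturbation as $\zeta\to\infty$ solves a Benjamin--Ono equation, driven by a Stokes layer of thickness $h$. This regime was found formally by Zhuk and Ryzhov \cite{ZR} and by Smith and Burggraf \cite{SB}. The leading profile \eqref{ustar} below, and the observation that the cubic term changes only the phase, are taken from that formal theory.

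A wave of amplitude $a$ in these units has physical velocity $\al a$ and wall shear $\nu^{-1/2}a/h$. We need $a\gg h^{1/2}$. At this size the wave cannot be treated as a perturbation of the linearized flow, and three interactions have to be kept.

First, the cubic frequency shift $a^2$ exceeds the growth rate $h$. We put it into the phase, and the linearized amplitude equation becomes triangular (Lemma \ref{lin}).

Second, the wave generates a mean flow in a layer of thickness $h^{1/2}$ and strongly advects it. A change of variables of von Mises type removes this advection (Lemma \ref{straight}).

Third, there are closed streamlines at the critical layer. We solve the advection-diffusion equation for the vorticity there exactly, instead of expanding it. The solution must vary slowly in the frame of the wave, because we can solve the wall layer problem only for slowly varying sources. A direct energy estimate gives this only for $a\ll h^{1/2}$. The main new tool is a vector field that follows the streamlines as the closed cells grow, used with a time-dependent weight on time derivatives (Lemma \ref{crit}).

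These three steps lose fixed powers of $h$. The passage from the lower deck to \eqref{NS}, including all non-parallel effects, gains $\al^{1/2}$. We take $\al=h^P$ with $P$ large and correct the solution to any order, in the spirit of Grenier's high order approximations \cite{Gr}.

\subsection{Existing Literature}

For the Prandtl equation, the theory of monotone solutions goes back to Oleinik \cite{OS}. See \cite{XZ,JLY} for global solutions and \cite{GWZ} for dynamic stability. Steady Prandtl expansions, including that of the Blasius layer, were constructed and justified in \cite{GI1,GI2,GZ,IM}. Unsteady expansions hold for analytic data \cite{SC}, and for Gevrey perturbations of concave shear flows \cite{GMM}. The unsteady triple deck system is locally well posed for analytic data \cite{IV}.

For profiles that are unstable for the Euler equations, nonlinear instability is proved in \cite{Gr} and reaches order one in $L^\infty$ \cite{GN2}. This does not apply to concave profiles such as that of Blasius. For these, growing Tollmien--Schlichting modes were constructed under the parallel flow approximation in \cite{GGN,CWZ}. Grenier and Nguyen \cite{GN1} reached the amplitude $\nu^{1/4+\epsilon}$ for shear flows under a spectral assumption.

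The closest work is that of Bian and Grenier \cite{BG2}. With a force of size $\nu^N$, they reach $\nu^{1/4+\epsilon}$ for general Prandtl layers and, in our scaling, $\nu^{1/8+\epsilon}$ for shear flows. The thinnest sublayer there has size $\nu^{5/8}$, so the wall shear is unchanged at leading order. Nonlinear critical layers in Tollmien--Schlichting waves were studied formally in \cite{GD}. None of these results is used in our proofs.

\section{Preliminaries}

\subsection{Scales}

Two absolute constants will be chosen, first a small $\delta_0>0$ and then a large $P$. Define $h$ and the other parameters by
\[
\sqrt\nu=h^2\al^4,\quad \al=h^P,\quad \ve=h^2\al^3,\quad M=h^{-\delta_0},\quad a=Mh^{1/2},\quad K=M/h .
\]
Let $\sigma(x)=\p_YU(x,0)$ and $U_\infty(x)=U(x,\infty)$. Near $x_*$, let $k(x)>0$ solve
\[
d+h\mu=1,\qquad\text{where}\quad d=k^2U_\infty^2/\sigma,\quad \rho=k\sigma,\quad \mu=\rho/\sqrt2 .
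\]
Note that $|\p_xU|\le C\min(Y,1)$. Hence there is an interval $I'$ around $x_*$, independent of $\nu$, near which \eqref{att} holds with $c_0/2$ and
\begin{equation}\label{gam}
\tfrac54\gamma\le\mu\le\tfrac32\gamma
\end{equation}
for a number $\gamma$ bounded above and below. Extend $k$ and $\mu$ from $I'$ to $\R$, keeping these bounds and bounded derivatives, and put $\rho=\sqrt2\mu$, $d=1-h\mu$ everywhere. Choose $\chi\in C_c^\infty(I';[0,1])$ equal to $1$ on an interval $I$ around $x_*$. We also fix a cutoff $\chi_0\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. Set
\[
\tau=\frac{t-T_\nu}{\nu^{1/4}},\qquad \zeta=\frac Y\al,\qquad s=\frac\zeta h,\qquad R=a\chi(x)e^{\mu\tau},\qquad c=1-\frac{R^2}2,
\]
\begin{equation}\label{phase}
\theta=\frac1\ve\int_{x_*}^xk\,dx'-\frac\tau h+\Theta,\qquad \Theta=\frac{R^2}{4h\mu}.
\end{equation}
We treat $\theta\in\R/2\pi\mathbf Z$ as an independent variable and let $\tau$ range over $(-\infty,0]$. The operators $h^2\al^2\p_t$ and $\ve\p_x$ become
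\[
D=h\p_\tau-c\p_\theta,\qquad \p=k\p_\theta+\ve(\p_x+\Theta_x\p_\theta).
\]
From now on $\nabla=(\p,\al^{-2}\p_\zeta)$ and $J\psi=(\psi_\zeta,-\al^2\p\psi)$. We seek $\bu^\nu=\bU^\nu+\al\bw$, with $\bw=J\psi$ and $\psi=\psi_\zeta=0$ on $\zeta=0$. Put $\bW=\bU^\nu/\al$. Up to a gradient, the additional force is $h^{-2}\al^{-1}\cN(\psi)$, where
\begin{equation}\label{N}
\cN(\psi)=D\bw+\bW\cdot\nabla\bw+\bw\cdot\nabla\bW+\bw\cdot\nabla\bw-h^2(\p_\zeta^2+\al^4\p^2)\bw .
\end{equation}
To define $\bW$ for all $\tau\le0$, replace its argument $t$ by $t\chi_0(t/\al^2)$. This changes nothing on $[0,T_\nu]$, because $\nu^{1/4}=h\al^2$. Let $Z=(1+\zeta)\p_\zeta$. By \eqref{bounds} and $U_2^\nu=-\int_0^y\p_xU_1^\nu$,
\begin{equation}\label{bg}
\bW=O(\al^{-1}),\qquad \frac{W_2}{1+\zeta}=O(\al^4),\qquad \bW-(\al^{-1}U,0)=O(\al+\al^4\zeta),
\end{equation}
where $U=U(x,\al\zeta)$. These bounds persist under any number of derivatives $\p_\tau,\p_x,Z$.

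We write $f_n$ for the Fourier coefficients of a scalar function in $\theta$, $\bar f$ for its mean, and $\tilde f=f-\bar f$. All unknowns and sources are real, and are independent of $\theta$ for $x\notin I'$. Every construction below preserves these two properties.

\subsection{Function classes}

Let $\|f\|$ be the $L^2$ norm of $e^{-\gamma\tau}f$ in $(\tau,x,\theta)$ and in the normal variable under consideration, if there is one. Define
\begin{equation}\label{kappa}
\xi(\tau)=Mh^{-1/8}e^{\gamma\tau},\qquad \kappa(\tau)=h^{-7/8}(1+\xi)^{3/4},\qquad\text{so that}\quad h\kappa\le 2Mh^{1/32}.
\end{equation}
The \emph{tangential fields} are $\kappa^{-1}\p_\tau$, $K^{-1}\p_x$ and $K^{-1}\p_\theta$, and $\Gamma$ denotes any product of them. All derivatives of $\log\kappa$ are bounded, so we may use $\kappa^{-i}\p_\tau^i$ in place of $(\kappa^{-1}\p_\tau)^i$.

A \emph{class} is a set of families of functions indexed by $h$. It is defined by requiring each of a list of norms to be bounded uniformly in $h$:
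\begin{align*}
\cW_0:&\quad\|\Gamma f\|, && f=f(\tau,x,\theta),\\
\cW:&\quad\|(1+h^{1/2}s)^n(K^{-1/2}\p_s)^j\Gamma f\|, && f=f(\tau,x,\theta,s),\\
S^\circ(W):&\quad\|W^{-1}(1+\zeta)^{-1/2}(K^{-1}Z)^j\Gamma f\|, && f=f(\tau,x,\theta,\zeta).
\end{align*}
Here $n,j,\Gamma$ are arbitrary, and $W$ is a product of powers of functions $1+\epsilon\zeta$ with $0<\epsilon\le1$. We put $S(W)=S^\circ(W)+\cW$. Requiring in addition rapid decay in $\al^2\zeta$, or in $\zeta/\Lambda$, gives the classes
\[
S_0(W)=\bigcap_nS^\circ\big(W(1+\al^2\zeta)^{-n}\big)+\cW,\qquad S_\Lambda=\bigcap_nS^\circ\big((1+\zeta/\Lambda)^{-n}\big)+\cW .
\]
A superscript $\sharp$ on $\cW$, $\cW_0$, or a class built from them, means that both $\kappa$ and $K$ are replaced by $M^2$. This gives a smaller class of smoother functions.

\emph{In $h^{-C}$ and $M^C$ the exponent $C$ is absolute.} It does not depend on $P$, on the number of derivatives, or on the required accuracy, and in $M^C$ it does not depend on $\delta_0$. Multiplicative constants may depend on all of these. In particular, powers of $\log(1/\al)$ are absorbed in $h^{-C}$.

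Sobolev's inequality, in the normal variable $s$ or $\log(1+\zeta)$, gives pointwise bounds with a loss $h^{-C}$, or $M^C$ in the $\sharp$ classes. By Leibniz's rule,
\begin{equation}\label{prod}
\cW^\sharp\cdot\cW\subset M^C\cW,\qquad S(W)\cdot\cW\subset h^{-C}\cW,\qquad S(W)\cdot S(W')\subset h^{-C}S(WW').
\end{equation}
Each of $\p_\tau,\p_x,\p_\theta,Z$ maps $S(W)$ into $h^{-C}S(W)$, and traces on $\zeta=0$ lie in $h^{-C}\cW_0$. The same holds for $S_0$ and $S_\Lambda$. We shall use the weights
\[
g=(1+\al\zeta)^{-1},\qquad m=(1+\zeta)g\simeq\min(1+\zeta,\al^{-1}).
\]
Comparing weights gives
\begin{equation}\label{incl}
S_0(1)\subset S_0(mg)\subset\al^{-1}S_0(g),\qquad \al S_0(1)\subset S_0(g),\qquad \al^{1/2}S_0(1)\subset S(g^{1/2}).
\end{equation}

\subsection{Two linear problems}

Define
\[
\cV=\{b:\ h^{1/2}b,\ b_\theta,\ b_s\in\cW\},\qquad \cV^*=\Big\{F\in\cW:\ \int_s^\infty\bar F\in\cW\Big\}.
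\]
Multiplication by $s$ and the integral $\int_s^\infty$ map $\cW$ into $h^{-1/2}\cW$. The integral $\int_0^\infty ds$ maps $\cW$ into $h^{-1/4}\cW_0$. We call $f$ \emph{thin} if $s^nf\in\cW$ for all $n$. Then $\cV^*$ contains $h^{1/2}\cW$, all thin functions, and all elements of $\cW$ of mean zero.

\begin{lemma}\label{model}
For $F\in\cV^*$, the problem
\[
h\bar v_\tau-v_\theta-v_{ss}=F,\qquad v|_{s=0}=0,
\]
has a solution $v\in\cV$ with $v_{ss},\,h\bar v_\tau\in\cW$. The same holds in the $\sharp$ classes.
\end{lemma}

\begin{proof}
For $n\ne0$, solve $-inv_n-v_n''=F_n$. Testing with $v_n$ gives $|n|\|v_n\|^2+\|v_n'\|^2\le2\|F_n\|\|v_n\|$. Hence
\[
\|v_\theta\|+\|\tilde v_s\|+\|\tilde v_{ss}\|\lesssim\|\tilde F\|.
\]
For the mean, solve the heat equation from $\tau=-\infty$. If its source is $G_s+G'$, testing with $\bar v$ and with $\bar v_\tau$ gives
\[
h^{1/2}\|\bar v\|+\|\bar v_s\|\lesssim\|G\|+h^{-1/2}\|G'\|,\qquad h\|\bar v_\tau\|+\|\bar v_{ss}\|\lesssim\|G_s+G'\|.
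\]
We use this with $G=-\int_s^\infty\bar F$. The derivatives $\p_\tau,\p_x,\p_\theta$ commute with the equation. The estimates remain true with an extra weight $\kappa^{-i}$, since $\kappa$ is nondecreasing.

The weight $(1+h^{1/2}s)^n$ produces additional sources of the form $h^{1/2}v_s$, $hv$ and $h^{1/2}G$, with lower powers of the weight. These are covered by induction on $n$. Finally, the equation expresses $K^{-1}\p_s^2$ through tangential fields and derivatives of $F$. This bounds the normal derivatives of even order of all the listed quantities, and interpolation bounds those of odd order.
\end{proof}

\begin{lemma}\label{leray}
Let $G$ be a vector field independent of $\theta$, with components in $S^\circ(g^{1/2})$. There is $\psi$, independent of $\theta$ and vanishing on $\zeta=0$, such that $J\psi-G$ is a gradient and $J\psi,\ (1+\zeta)^{-1}\psi\in S^\circ(g^{1/2})$.
\end{lemma}

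\begin{proof}
The measure defining $S^\circ(g^{1/2})$ is comparable to $(\al+(1+\zeta)^{-1})d\zeta$. Put $\ve'=\al^2\ve$. Let $\bw=J\psi$ be the Leray projection of $G$ in the variables $(x/\ve',\zeta)$. Then $\|\bw\|\le\|G\|\lesssim\al^{-1/2}$, and
\[
\psi_{\zeta\zeta}+\ve'^2\psi_{xx}=\p_\zeta G_1-\ve'\p_xG_2,\qquad\psi|_{\zeta=0}=0.
\]
Tangential derivatives commute with this problem. The function $\zeta\psi_\zeta$ solves it with $G$ replaced by $\zeta G_\zeta+(2w_1-G_1,0)$; this is justified by difference quotients of dilations. Moreover,
\[
\p_\zeta(w_1-G_1)=\ve'\p_x(w_2-G_2),\qquad \p_\zeta w_2=-\ve'\p_xw_1 .
\]
By induction, $\|(K^{-1}Z)^j\Gamma\bw\|\lesssim\al^{-1/2}$.

Let $f$ be such a derivative of $w_1-G_1$ or of $w_2$. The last two identities give $\|f_\zeta\|\lesssim\ve'K\al^{-1/2}\le\al^{3/2}$. Hence $\sup_\zeta\|f(\cdot,\zeta)\|^2\lesssim\al$. Splitting the integral at $\zeta=1/\al$, we get $\|(1+\zeta)^{-1/2}f\|\lesssim1$. This proves the claim for $\bw$. The claim for $(1+\zeta)^{-1}\psi$ follows from Hardy's inequality and $Z\big((1+\zeta)^{-1}\psi\big)=w_1-(1+\zeta)^{-1}\psi$.
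\end{proof}

\section{The nonlinear wave in the lower deck}\label{sec3}

In this section $u=A(\tau,x,\theta)+b$, where $\bar A=0$ and $b$ decays as $\zeta\to\infty$. Put
\[
\phi=-\int_\zeta^\infty b\,d\zeta',\qquad Q=\phi|_{\zeta=0},\qquad \psi=\int_0^\zeta u\,d\zeta'=\zeta A-Q+\phi .
\]
The lower deck operator is
\begin{equation}\label{P}
\cP(u)=Du+\rho(\zeta u_\theta-\psi_\theta)+d|\p_\theta|A_\theta+uu_\theta-\psi_\theta u_\zeta-h^2u_{\zeta\zeta}.
\end{equation}
It is the sum of its limit at infinity and a decaying part. In the variable $s$ these are
\begin{align}
\cP^\infty(u)&=DA+d|\p_\theta|A_\theta+AA_\theta+\rho Q_\theta,\qquad Q=-h\int_0^\infty b\,ds,\label{Pinf}\\
\cP^b(u)&=Db-b_{ss}+\rho h\Big(sb_\theta+\int_s^\infty b_\theta\Big)+B_1(A,b)+B_2(b,b),\label{Pb}
\end{align}
where
\[
B_1(A,b)=(Ab)_\theta-sA_\theta b_s,\qquad B_2(b,\hat b)=b\hat b_\theta-\hat b_s\int_0^sb_\theta .
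\]
Only finitely many exponents occur in the factors $M^C$ of this section. We fix $\delta_0$ so small that all these factors are at most $h^{-1/64}$.

\subsection{The wall layers}

Let $\lambda=\sqrt{-i}=e^{-i\pi/4}$, and expand $e^{-s\sqrt{z-i}}=\sum_je_j(s)z^j$ near $z=0$. Then $e_0=e^{-\lambda s}$, and $e_j''=-ie_j+e_{j-1}$, $e_j(0)=0$ for $j\ge1$. The Stokes layer of the first harmonic of $A$ is
\[
\cB A=-2\re\sum_{j=0}^{15}e_j(s)\,(h\p_\tau)^jA_1\,e^{i\theta}.
\]
It satisfies
\begin{equation}\label{stokes}
(h\p_\tau-\p_\theta-\p_s^2)\cB A=-2\re\big(e_{15}\,(h\p_\tau)^{16}A_1\,e^{i\theta}\big).
\end{equation}
Its term $j=0$ contributes $i\rho h\lambda^{-1}A_1=h\mu(i-1)A_1$ to the first Fourier coefficient of $\rho Q_\theta$. Since $d+h\mu=1$, the first coefficient of the linear part of $\cP^\infty(A+\cB A)$ is
\begin{equation}\label{mode1}
h(\p_\tau-\mu)A_1+\tfrac i2R^2A_1+h\rho\sum_{j=1}^{15}c_j(h\p_\tau)^jA_1,
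\end{equation}
with numerical constants $c_j$. The term $-h\mu A_1$ is the viscous instability.

Write $A^>$ for the sum of the modes $|n|\ge2$ of $A$. Let $\cU$ be the class of functions $u=A+b$ such that
\[
u|_{s=0}=0,\qquad A_{\pm1}\in\cW_0,\qquad A^>_\theta\in h^{1/2}\cW_0,\qquad b-\cB A\in h^{1/4}\cV .
\]
Let $\cG$ be the class of sources $F=F^\infty+F^b$ such that
\[
\overline{F^\infty}=0,\qquad F^\infty_{\pm1}\in h\cW_0,\qquad F^\infty\in h^{1/2}\cW_0,\qquad F^b\in h^{1/4}\cV^*.
\]
Our first approximation is $u^\star=A^\star+b^\star$, where
\begin{equation}\label{ustar}
A^\star=2R\cos\theta-R^2\cos2\theta,\qquad b^\star=\cB A^\star+R^2e^{-s}\cos2\theta .
\end{equation}
It belongs to $Ma\,\cU^\sharp$. By \eqref{stokes}, $\cP^b(u^\star)$ is $a^2$ times a thin function.

The first and second Fourier coefficients of $A^\star A^\star_\theta$ are $-iR^3/2$ and $iR^2$. They cancel the leading linear terms in these two modes, and $R_\tau=\mu R$. So the modes $\pm1$ of $\cP^\infty(u^\star)$ are $O(ah^2)$, and the other modes are $O(a^3)$. Therefore
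\begin{equation}\label{res0}
\cP(u^\star)\in Mah^{1/4}\cG^\sharp .
\end{equation}

The next three lemmas hold also when every class is replaced by its $\sharp$ version, with the same proofs.

\begin{lemma}\label{bil}
Let $u,\hat u\in\cU$, with one of them in $\cU^\sharp$. Then
\[
B_2(b,\hat b)\in M^Ch^{-1/4}\cG,\qquad (A\hat A)_\theta,\ B_1(A,\hat b)\in M^Ch^{-1/2}\cG .
\]
\end{lemma}

\begin{proof}
We estimate the $\sharp$ factor in $L^\infty$ of the tangential variables, and omit the factors $M^C$. A product of two first harmonics has no first harmonic. So the modes $\pm1$ of $(A\hat A)_\theta$ lie in $h^{1/2}\cW_0$, and the remaining modes lie in $\cW_0$.

The function $B_1(A,\cB\hat A)$ is thin. For $v=\hat b-\cB\hat A$ we have $B_1(A,v)\in h^{-1/4}\cW$, and
\[
\int_s^\infty\overline{B_1(A,v)}=\overline{A_\theta\Big(s\tilde v+\int_s^\infty\tilde v\Big)}\in h^{-1/4}\cW .
\]

Finally, $b$ and $\int_0^sb_\theta$ are of size $O(1)$ in $L^\infty_s$, together with their normalized derivatives. For $v=b-\cB A$ this follows from $\|v\|_{L^\infty_s}^2\le2\|v\|_{L^2_s}\|v_s\|_{L^2_s}$ and from the Cauchy--Schwarz inequality. Also $\hat b_\theta,\hat b_s\in\cW$. Hence $B_2(b,\hat b)\in\cW$. Moreover,
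\[
\int_s^\infty\overline{B_2(b,\hat b)}=\overline{\hat b\int_0^sb_\theta}\in\cW,
\]
because the mean of $\hat b$ does not contribute.
\end{proof}

Since $ah^{-1/2}=M$ is large, the terms $B_1(A^\star,b)$ and $(A^\star A)_\theta$ are not perturbative. We treat the first one by a change of variables. With $q=c-A^\star$, let
\[
\cS b=Db+B_1(A^\star,b)-b_{ss}=hb_\tau-(qb)_\theta+sq_\theta b_s-b_{ss}.
\]

\begin{lemma}\label{straight}
For $F\in\cV^*$ there is $b\in M^C\cV$ with $b|_{s=0}=0$ and $\cS b-F\in M^Ch^{1/32}\cV^*$.
\end{lemma}

\begin{proof}
\textit{Step 1. The substitution $r=qs$.} All derivatives of $q-1$ are $O(a)$. Under the substitution, a derivative $\p_\tau$, $\p_x$ or $\p_\theta$ acquires a term $O(a)s\p_s=O(M)h^{1/2}s\,\p_s$. Since $MK^{1/2}\le\min(\kappa,K)$, the substitution and its inverse preserve $\cW$.

They also map $\cV^*$ into $M\cV^*$. Indeed, if $\hat F(r)=F(r/q)$, then
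\[
\int_r^\infty\hat F-\int_r^\infty F=(q-1)\int_r^\infty F+q\int_{r/q}^rF\in ah^{-1/2}\cW=M\cW .
\]
Here the last integral is $r(1-1/q)$ times an average of dilations of $F$.

\textit{Step 2. The transformed equation.} For $b=q^{-1}v(\tau,x,\theta,qs)$, a direct computation gives
\[
b_s=v_r,\qquad b_\theta=q^{-1}v_\theta+q^{-2}q_\theta(rv_r-v),\qquad -(qb)_\theta+sq_\theta b_s=-v_\theta .
\]
In particular, $v\in\cV$ implies $b\in M\cV$. It also follows that
\begin{align*}
\cS b={}&(h\bar v_\tau-v_\theta-v_{rr})\\
&+(1-q)v_{rr}+hq^{-1}\tilde v_\tau+h(q^{-1}-1)\bar v_\tau+hq^{-2}q_\tau(rv_r-v).
\end{align*}
Take $v$ from Lemma \ref{model} with source $\hat F$. We estimate the four terms in the second line, omitting the factor $M$ in the size of $\hat F$.

The first term lies in $a\cV^*$, since $v_r,v_{rr}\in\cW$. The second is the sum of $h\tilde v_\tau$, which has mean zero, and an element of $aMh^{1/32}\cW$. By \eqref{kappa}, both lie in $M^2h^{1/32}\cV^*$. The oscillatory part of the third term lies in $a\cW$. Since $\overline{q^{-1}}-1=O(a^2)$, its mean lies in $a^2Mh^{1/32}h^{-1/2}\cW\subset M^3h^{1/32}\cV^*$. The fourth lies in $ah^{1/2}\cW\subset a\cV^*$. Returning to the variable $s$ by Step 1 completes the proof.
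\end{proof}

Let $\cL^\star$ be the linearization of $\cP$ at $u^\star$.

\begin{lemma}\label{lin}
For $F\in\cG$ there is $u\in M^C\cU$ with $\cL^\star u-F\in M^Ch^{1/32}\cG$.
\end{lemma}

\begin{proof}
\textit{Step 1. Construction.} Lemma \ref{straight}, applied to $F^b$, gives $b^1\in M^Ch^{1/4}\cV$. The corresponding $Q^1$ satisfies $Q^1_\theta\in M^Ch\cW_0$. Put $f=F^\infty-\rho Q^1_\theta$, and define the real function $A$ of mean zero by
\begin{gather}
in(dn-1)A_n=f_n\quad(n\ge3),\qquad 2i(A_2+RA_1)=f_2,\label{A2}\\
h(\p_\tau-\mu)A_1-iR^2\re A_1=f_1-\tfrac12Rf_2,\qquad A_1|_{\tau=0}=0.\label{A1}
\end{gather}
Equation \eqref{A1} is triangular. We solve it first for the real part and then for the imaginary part, using the operator
\[
G\mapsto-\int_\tau^0e^{\mu(\tau-\tau')}G(\tau')\,d\tau' .
\]
This operator preserves $\cW_0$. For $x$-derivatives this follows from Young's inequality and $\mu\ge\frac54\gamma$. The $\tau$-derivatives are then read off from the differential equation. Since $R^2/h=O(M^2)$, we get $A_1\in M^C\cW_0$ and $A^>_\theta\in M^Ch^{1/2}\cW_0$. Set
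\[
b=\cB A-A^>e^{-s}+b^1,\qquad u=A+b\in M^C\cU .
\]

\textit{Step 2. The error at infinity.} The first Fourier coefficient of $(A^\star A)_\theta$ is
\[
i\big(RA_2-\tfrac12R^2A_{-1}-\tfrac12R^2A_3\big).
\]
Add \eqref{mode1} and use \eqref{A2}, \eqref{A1}. The error in the first mode consists of $-\frac i2R^2A_3$ and the last sum in \eqref{mode1}. It lies in $M^Ch^{1+1/32}\cW_0$.

In the modes $|n|\ge2$, the errors are $hA^>_\tau$, terms of size $aA^>_\theta$, and terms of size $a^2A_{\pm1}$. They lie in $M^Ch^{1/2+1/32}\cW_0$.

\textit{Step 3. The decaying error.} It equals
\begin{align*}
&(\cS b^1-F^b)+\cS(\cB A-A^>e^{-s})+B_1(A,b^\star)\\
&\qquad+\rho h\Big(sb_\theta+\int_s^\infty b_\theta\Big)+B_2(b^\star,b)+B_2(b,b^\star).
\end{align*}
The first term is controlled by Lemma \ref{straight}. The second and third are $M^Ch^{1/2}$ times thin functions, by \eqref{stokes} and \eqref{kappa}. The fourth has mean zero and lies in $M^Ch^{1/2}\cW$. The last two lie in $M^Cah^{-1/4}\cG$ by Lemma \ref{bil}. So every term after the first lies in $M^Ch^{1/4}\cG$.
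\end{proof}

\begin{proposition}\label{wave}
There is $u^0=A^0+b^0$ such that
\[
u^0-u^\star\in M^Cah^{1/4}\cU^\sharp,\qquad \cP(u^0)\in\al\cG^\sharp .
\]
Let $\cL$ be the linearization of $\cP$ at $u^0$. For every $F\in\cG$ and every $j$, there is $u\in M^C\cU$ with $\cL u-F\in h^j\cG$.
\end{proposition}

\begin{proof}
Start from \eqref{res0} and correct the residual repeatedly by the $\sharp$ version of Lemma \ref{lin}. The sum of the corrections stays in $M^Cah^{1/4}\cU^\sharp$. By Lemma \ref{bil}, each correction multiplies the size of the residual by
\[
M^C\big(h^{1/32}+ah^{1/4}h^{-1/2}\big)\lesssim h^{1/64}.
\]
Finitely many steps give $u^0$. Lemma \ref{bil} also shows that $\cL-\cL^\star$ maps $\cU$ into $M^Ch^{1/4}\cG$. Iterating Lemma \ref{lin} therefore gives the second claim.
\end{proof}

\subsection{The critical layer}

Let $\Lambda\ge h^{-1}$ be a fixed power of $h^{-1}$. In this subsection the exponents $C$ may depend on that power. Outside the wall layers, the wave $u^0$ transports vorticity by the operator
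\[
\cT=h\p_\tau+(\rho\zeta-c+A^0)\p_\theta-(\zeta A^0-Q^0)_\theta\,\p_\zeta-h^2\p_\zeta^2 .
\]
We consider $\cT$ for $\zeta\in\R$ and use Prandtl's transposition $\eta=\rho\zeta-c+A^0$. In this variable $\cT$ becomes
\[
\cK=h\p_\tau+\eta\p_\theta+E\p_\eta-h^2\rho^2\p_\eta^2,\qquad E=h(A^0-c)_\tau+(A^0-c)A^0_\theta+\rho Q^0_\theta .
\]
The coefficient $E$ does not depend on $\eta$.

Call a function $\ell$ a \emph{multiplier} if $|\p_{\tau,x,\theta}^j\p_\eta^i\ell|\le C_{ij}M^{2j}h^{-i/2}$ for all $i,j$. By Proposition \ref{wave},
\begin{equation}\label{E}
E=E^\star+E',\qquad E^\star=2R\sin\theta,\qquad E'=M^Cah^{1/4}\times(\text{a multiplier}).
\end{equation}
Let $\cH$ be the class defined, for $\eta\in\R$, by the norms
\[
\|(\eta/\Lambda)^n(K^{-1}\eta\p_\eta)^i(K^{-1}\p_\eta)^j\Gamma f\| .
\]

\begin{lemma}\label{crit}
For $F\in h\cH$, the equation $\cK\omega=F$ has a solution $\omega\in\cH$.
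\end{lemma}

\begin{proof}
Cut off $F$ for very negative $\tau$ and solve forward with zero data. The solution is smooth and rapidly decreasing in $\eta$. The bounds below are uniform in the cutoff, so we may pass to the limit.

Let $\cH_n$ be defined like $\cH$, but without the field $\eta\p_\eta$ and with at most $n$ factors $\kappa^{-1}\p_\tau$. Put
\[
\cH_n^*=h\cH_n+h^{3/2}\p_\eta\cH_n .
\]
Multipliers preserve $\cH_n$ and $\cH_n^*$. We first prove by induction on $n$ that, for every multiplier $\ell\ge0$,
\begin{equation}\label{ind}
(\cK+h\ell)\omega\in\cH_n^*\quad\Longrightarrow\quad\omega\in\cH_n .
\end{equation}

\textit{Step 1. The case $n=0$.} The drift is divergence free. So if $(\cK+h\ell)\omega=G+G'_\eta$, then
\begin{equation}\label{en}
h\|\omega\|^2+h^2\|\omega_\eta\|^2\lesssim\|G\|\|\omega\|+h^{-2}\|G'\|^2 .
\end{equation}
Let $\omega'$ be obtained from $\omega$ by applying factors $K^{-1}\p_\theta$, $K^{-1}\p_x$, $\eta/\Lambda$, and exactly $j$ factors $K^{-1}\p_\eta$. We claim that $\|\omega'\|+h\|\omega'_\eta\|\lesssim1$. We use induction on $j$ and, for fixed $j$, on the number of other factors.

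Let $j=0$. The commutators come from derivatives of $E$, $\rho$ and $\ell$, and from the weight. We have $a/K=h^{3/2}$, $a/\Lambda\le h$ and $h/K\le h^{3/2}$. The induction hypothesis therefore gives $\|G\|\lesssim h$ and $\|G'\|\lesssim h^{3/2}$ in the equation for $\omega'$. Now apply \eqref{en}.

Let $j\ge1$. Since $K^{-1}\le h$, the claim for $j-1$ already gives $\|\omega'\|\lesssim1$. The new commutator $[K^{-1}\p_\eta,\eta\p_\theta]=K^{-1}\p_\theta$ adds a source with $j-1$ normal derivatives, so $\|G\|\lesssim1$. Then \eqref{en} gives $h\|\omega'_\eta\|\lesssim1$.

\textit{Step 2. A vector field adapted to the streamlines.} We cannot treat $\kappa^{-1}\p_\tau$ in the same way, because $a/\kappa\gg h^{3/2}$. The field $\cT^\star=\eta\p_\theta+E^\star\p_\eta$ annihilates the pendulum energy $H=\eta^2/2+2R\cos\theta$. Define
\[
\beta=\frac\mu\eta\Big(H\chi_0\Big(\frac H{4a}\Big)-2R\cos\theta\Big),\qquad \varsigma=\frac\beta\eta=\mu\Big(\frac{\chi_0}2-(1-\chi_0)\frac{2R\cos\theta}{\eta^2}\Big).
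\]
Here $\chi_0=\chi_0(H/4a)$ equals $1$ for $\eta^2\le4a$ and vanishes for $\eta^2\ge20a$. Hence $\varsigma$, $a^{-1/2}\beta$ and $\beta_\eta$ are multipliers, and
\begin{equation}\label{vs}
|\varsigma|\le\mu/2\le\tfrac34\gamma .
\end{equation}
From $\cT^\star H=0$ we get $\cT^\star(\eta\beta)=\mu\eta E^\star$, that is, $\cT^\star\beta=(\mu-\varsigma)E^\star$. Since $E^\star_\tau=\mu E^\star$, this gives the exact identity
\begin{equation}\label{key}
[\p_\tau+\beta\p_\eta,\cT^\star]=\beta\p_\theta+(\mu E^\star-\cT^\star\beta)\p_\eta=\varsigma\,\cT^\star .
\end{equation}
With $\xi$ as in \eqref{kappa}, put
\[
\vartheta=\frac\xi{1+\xi},\qquad V=\kappa^{-1}(\p_\tau+\vartheta\beta\p_\eta).
\]
Since $a^{1/2}K\le\kappa$, the field $V$ differs from $\kappa^{-1}\p_\tau$ by a multiplier times $K^{-1}\p_\eta$. By \eqref{key} and $\kappa'/\kappa=\frac34\gamma\vartheta$,
\begin{align*}
[V,\cT^\star]&=\kappa^{-1}\vartheta\varsigma\,\cT^\star+\kappa^{-1}(1-\vartheta)\mu E^\star\p_\eta,\\
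[V,h\p_\tau]&=\tfrac34h\gamma\vartheta V-h\kappa^{-1}(\vartheta\beta)_\tau\p_\eta .
\end{align*}
Substitute $\cT^\star=\cK-h\p_\tau-E'\p_\eta+h^2\rho^2\p_\eta^2$ on the right of the first line. We obtain
\begin{equation}\label{comm}
[V,\cK]=h\ell_1V+\kappa^{-1}\vartheta\varsigma\,\cK+h^{3/2}\big(\ell_2\p_\eta+\ell_3K^{-1}\p_\eta^2\big),\qquad \ell_1=\vartheta\big(\tfrac34\gamma-\varsigma\big),
\end{equation}
where the $\ell_i$ are multipliers. To check the size of the last two terms, note first that
\[
\kappa^{-1}(1-\vartheta)|E^\star|\lesssim h^{7/8}\xi^{-1}ae^{\gamma\tau}=h^{3/2}.
\]
By \eqref{gam}, the same bound holds for derivatives. The other contributions come from $h\p_\tau$, from $E'$, and from the diffusion. Their coefficients are bounded by $h\kappa^{-1}$, $M^Cah^{1/4}\kappa^{-1}$ and $h^2K\kappa^{-1}$ respectively, and each of these is $O(h^{3/2})$. By \eqref{vs}, $\ell_1\ge0$. This sign is the reason for letting $\kappa$ increase with time.

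\textit{Step 3. The induction.} Assume \eqref{ind} for $n$, and let $F=(\cK+h\ell)\omega\in\cH^*_{n+1}$. Then $\omega\in\cH_n$ and $VF\in\cH_n^*$. By \eqref{comm},
\[
\big(\cK+h(\ell+\ell_1)\big)V\omega\in\cH_n^* .
\]
Hence $V\omega\in\cH_n$, and so $\omega\in\cH_{n+1}$. This proves \eqref{ind}.

\textit{Step 4. The field $\eta\p_\eta$.} We have
\[
[K^{-1}\eta\p_\eta,\cK]=K^{-1}\cK+K^{-1}\big(-h\p_\tau-2E\p_\eta+3h^2\rho^2\p_\eta^2\big).
\]
Since $\kappa\lesssim K$ and $a/K=h^{3/2}$, the last operator maps $\cH_{n+1}$ into $\cH_n^*$. Its further commutators with $\eta\p_\eta$ are combinations of the same three terms. Thus \eqref{ind}, and induction on the number of factors $K^{-1}\eta\p_\eta$, give $\omega\in\cH$.
\end{proof}

We call $u=A+b$ a \emph{lower deck profile} if
\begin{equation}\label{ldp}
\bar A=0,\qquad A\in h^{-C}\cW_0,\qquad b\in h^{-C}S_\Lambda,\qquad u|_{\zeta=0}=0 .
\end{equation}

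\begin{proposition}\label{inner}
For $F\in S_\Lambda$ there is a lower deck profile $u$ with $\cL u-F\in\al\cG$.
\end{proposition}

\begin{proof}
Proposition \ref{wave} handles the $\cW$-component of $F$, so we may assume it is zero. Extend $F_\zeta$ to $\zeta<0$ by Seeley's operator \cite{Se}, followed by a cutoff. This is a linear extension that is bounded on every $H^j$.

The change of variables between $\zeta$ and $\eta$ preserves our bounds. Indeed, $\p_\tau$ and $\p_\theta$ acquire terms $O(a)\p_\eta$, and $aK\le\kappa$. The derivative $\p_x$ acquires a combination of $\p_\eta$ and $\eta\p_\eta$ with bounded coefficients. So Lemma \ref{crit} gives $\omega\in h^{-C}S_\Lambda$ with $\cT\omega=F_\zeta$ on $\zeta>0$.

Let $b^1=-\int_\zeta^\infty\omega$ and $\psi^1=\int_0^\zeta b^1$. Differentiating the linearization of \eqref{P}, we find
\[
\p_\zeta\cL b^1=\cT\omega+b^0\omega_\theta-\phi^0_\theta\,\omega_\zeta+b^1b^0_{\zeta\theta}-\psi^1_\theta\,b^0_{\zeta\zeta}.
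\]
Each of the last four terms has a factor in $h^{-C}\cW$. By \eqref{prod}, they all lie in $h^{-C}\cW$. The limit of $\cL b^1$ at infinity is $\rho Q^1_\theta$, which has mean zero. Hence $\cL b^1-F\in h^{-C}\cG$. The same is true with $b^1$ replaced by $b^1-e^{-s}\,b^1|_{\zeta=0}$, which vanishes on the wall. Proposition \ref{wave} reduces the remaining error to $\al\cG$.
\end{proof}

\section{Instability}

We now return to \eqref{N}. Define
\begin{align*}
\cY&=\{f:\ \tilde f\in S_0(g),\ \bar f\in S(g^{1/2})\},\\
\cX&=\{\psi:\ \psi=\psi_\zeta=0\text{ on }\zeta=0,\ \ (1+\zeta)^{-1}\psi\in\cY,\ \ J\psi\in\cY^2\},\\
\cF&=\{F=(F_1,F_2):\ \tilde F_1\in S_0(mg),\ \ \tilde F_2\in\al^{-1}S_0(g),\ \ \bar F\in S(g^{1/2})^2\}.
\end{align*}
Subscripts on vector fields denote components. We write $F\equiv F'$ if $F-F'=\nabla p$ for some $p$. From \eqref{prod} and the identity
\begin{equation}\label{adv}
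J\psi\cdot\nabla f=\psi_\zeta\,\p f-(1+\zeta)^{-1}\p\psi\,Zf
\end{equation}
we get
\begin{equation}\label{quad}
J\psi\cdot\nabla J\psi'\in h^{-C}\cY^2\subset h^{-C}\cF\qquad\text{for }\psi,\psi'\in\cX .
\end{equation}
If $\psi\in S_0(m)$ and $\bw=J\psi$, then \eqref{bg} gives
\begin{equation}\label{ray}
\bW\cdot\nabla\bw+\bw\cdot\nabla\bW-\cR\psi\in\al h^{-C}S_0(g)^2,
\end{equation}
where $\cR\psi=k\p_\theta(\al^{-1}U\psi_\zeta-U_Y\psi,\ -\al kU\psi_\theta)$ is the steady Rayleigh operator. It has the classical factorization
\begin{equation}\label{fact}
\cR(\al^{-1}U\varphi)=k\al^{-2}U^2\,\p_\theta(\varphi_\zeta,\,-\al^2k\varphi_\theta).
\end{equation}

\subsection{From the lower deck to the half-plane}

Let $u=A+b$ be a lower deck profile. With $\hat U=U/\sigma$, define
\[
\cE u=k^{-1}\Big(\al^{-1}\hat U\cA+e^{-Y}\int_0^\zeta b\Big),\qquad \cA=e^{-\al^2k\zeta|\p_\theta|}A .
\]
In the next lemma we assume $\al\Lambda\le1$, and the exponents depend on those in \eqref{ldp} and on that of $\Lambda$.

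\begin{lemma}\label{ext}
We have $\cE u\in h^{-C}\cX$ and, modulo gradients,
\[
\cN(\cE u)-\big(k^{-1}e^{-Y}\cP(u),0\big)\in\al^{1/2}h^{-C}\cF .
\]
\end{lemma}

\begin{proof}
Since $\bar A=0$, we have $\cA\in h^{-C}S_0(1)$. Hence $\Psi=k\cE u\in h^{-C}S_0(m)$. On the wall, $\Psi=0$ and $\Psi_\zeta=A+b=0$. This proves the first claim.

Write $\approx$ for equality modulo $\al h^{-C}S_0(1)$. By \eqref{incl}, such errors are acceptable. Primes denote $\p_Y$. We use two rules. In a term that contains $b$, $\phi$ or their derivatives, we may replace $\al^{-1}\hat U$, $\hat U'$, $e^{-Y}$, $\cA$ by $\zeta$, $1$, $1$, $A$. In a term whose coefficient is bounded and rapidly decreasing in $Y$, we may replace $\cA$ by $A$.

For $\bw=J\cE u$, these rules give $kw_1\approx\hat U'A+b$ and $w_2\approx0$. By \eqref{adv} and \eqref{ray},
\[
k\cN(\cE u)\approx\cR\Psi+\Big((D+\Psi_\zeta\p_\theta-\Psi_\theta\p_\zeta)(\hat U'A+b)-h^2b_{\zeta\zeta},\ 0\Big).
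\]
We compute $\cR\Psi$ from \eqref{fact} and $\int_0^\zeta b=\phi-Q$:
\begin{align*}
\cR(\al^{-1}\hat U\cA)&=-d\,(U/U_\infty)^2\big(|\p_\theta|\cA_\theta,\ \cA_{\theta\theta}\big),\\
\cR\big(e^{-Y}(\phi-Q)\big)&\approx\rho\big(\zeta b_\theta-\phi_\theta+(\hat U+\hat U')e^{-Y}Q_\theta,\ 0\big).
\end{align*}
The pressure $p=dk^{-2}|\p_\theta|\cA$ satisfies $k\nabla p\approx d(|\p_\theta|\cA_\theta,\cA_{\theta\theta})$. The terms that contain $b$ or $\phi$ add up to $\cP^b(u)$. Thus
\[
k\big(\cN(\cE u)+\nabla p\big)\approx\Big(e^{-Y}\cP^b(u)+\Xi,\ \ d\,(1-U^2/U_\infty^2)A_{\theta\theta}\Big),
\]
where
\[
\Xi=\hat U'DA+d\Big(1-\frac{U^2}{U_\infty^2}\Big)|\p_\theta|A_\theta+(\hat U'^2-\hat U\hat U'')AA_\theta+\rho(\hat U+\hat U')e^{-Y}Q_\theta .
\]
The second component has mean zero and lies in $h^{-C}S_0(g)$. So it contributes an element of $\al h^{-C}\cF$.

By \eqref{Pinf}, $\Xi|_{Y=0}=\cP^\infty(u)$. Hence $\Xi-e^{-Y}\cP^\infty(u)$ is a sum of four functions of mean zero. Their coefficients vanish at $Y=0$ and decrease rapidly in $Y$, so they are $O\big(Y(1+Y)^{-2}\big)=O(\al mg)$. This sum therefore lies in $\al h^{-C}S_0(mg)$, and the proof is complete.
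\end{proof}

Put $\psi^0=\cE u^0$, and let $L$ be the linearization of $\cN$ at $\psi^0$. Since $b^0\in h^{-C}\cW$, we have $\psi^0\in h^{-C}\cX$ with $C$ independent of $\Lambda$. Both $\cN$ and $\cP$ are quadratic. Applying Lemma \ref{ext} to $u^0$ and to $u^0\pm u$, we obtain, modulo gradients,
\begin{equation}\label{cons}
\cN(\psi^0)\in\al^{1/2}h^{-C}\cF,\qquad L\cE u-\big(k^{-1}e^{-Y}\cL u,0\big)\in\al^{1/2}h^{-C}\cF .
\end{equation}

\subsection{Correction to any order}

The next lemma gains a factor $1/m$. It thereby moves the error towards the lower deck.

\begin{lemma}\label{outer}
There is an absolute constant $C_1$ such that, for each $F\in\cF$, there is $\psi\in h^{-C_1}\cX$ with $F-L\psi\equiv F'$, where
\[
\tilde F'\in h^{-C_1}S_0(g)^2,\qquad \bar F'\in h^{-C_1}S(g^{1/2}/m)^2 .
\]
\end{lemma}

\begin{proof}
\textit{Step 1. The oscillatory part.} For $G\in S_0((1+\zeta)^{-1})$, the Cauchy--Schwarz inequality gives
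\begin{equation}\label{L1}
\int_0^\infty(1+\al^2\zeta)^n\|\Gamma G(\cdot,\zeta)\|\,d\zeta\lesssim|\log\al|^{1/2}.
\end{equation}
Since $\al g\le(1+\zeta)^{-1}$, this applies to $\al^2\tilde F_2$. So $p=-\al^2\int_\zeta^\infty\tilde F_2\in h^{-C}S_0(1)$. After subtracting $\nabla p$, we may assume that $\tilde F_2=0$ and $\tilde F_1\in h^{-C}S_0(mg)$.

By \eqref{att}, $U\gtrsim\al m$ for $\zeta\ge1$ and $x\in I'$. Therefore
\[
G=\frac{\al^2(1-\chi_0(\zeta))}{kU^2}\,\p_\theta^{-1}\tilde F_1\in h^{-C}S_0\big((1+\zeta)^{-1}\big).
\]
Elements of $\cW$ are $O(h^\infty)$ on $\zeta\ge1$, so we may take the $\cW$-component of $G$ to be zero. With $k_n=\al^2k|n|$, define
\begin{align*}
\varphi_n&=\frac12\int_0^\infty\Big(\operatorname{sgn}(\zeta-\zeta')e^{-k_n|\zeta-\zeta'|}+e^{-k_n(\zeta+\zeta')}\Big)G_n(\zeta')\,d\zeta',\\
\pi_n&=\frac12\int_0^\infty\Big(e^{-k_n|\zeta-\zeta'|}+e^{-k_n(\zeta+\zeta')}\Big)G_n(\zeta')\,d\zeta' .
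\end{align*}
Then
\[
\varphi_\zeta=G-\al^2k|\p_\theta|\pi,\qquad \pi_\zeta=-\al^2k|\p_\theta|\varphi,\qquad \varphi|_{\zeta=0}=0 .
\]
The kernels and their $x$-derivatives are $O(e^{-c'\al^2|\zeta-\zeta'|})$ for some $c'>0$, uniformly in $n\neq0$. So \eqref{L1} bounds the tangential derivatives of $\varphi$ and $\pi$, and the two equations bound their $Z$-derivatives. Hence $\varphi,\pi\in h^{-C}S_0(1)$, and $\psi^1=\al^{-1}U\varphi\in h^{-C}\cX$.

Let $p^1=k|\p_\theta|\pi$. By \eqref{fact},
\[
\cR\psi^1+\nabla(U_\infty^2p^1)=\Big((1-\chi_0)\tilde F_1+(\p-k\p_\theta)(U_\infty^2p^1),\,0\Big)+(U_\infty^2-U^2)\big(kp^1_\theta,\ k^2\varphi_{\theta\theta}\big).
\]
The right side differs from $\tilde F$ by an element of $h^{-C}S_0(g)^2$. By \eqref{quad} and \eqref{ray}, $L\psi^1-\cR\psi^1\in h^{-C}\cY^2$. Thus $F-L\psi^1\equiv F^1\in h^{-C}\cY^2$.

\textit{Step 2. The mean.} Both $\tilde F^1$ and the $\cW$-component of $\bar F^1$ already have the required form. Let $F^2\in h^{-C}S^\circ(g^{1/2})^2$ be the rest of $\bar F^1$. Integration from $\tau=-\infty$ preserves this class, since $\kappa$ is nondecreasing. Apply Lemma \ref{leray} to $h^{-1}\int_{-\infty}^\tau F^2$. This gives $\hat\psi$ with $DJ\hat\psi\equiv F^2$. Set
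\[
\psi^2=\hat\psi-\zeta e^{-\zeta}\,\hat\psi_\zeta|_{\zeta=0}\in h^{-C}\cX .
\]
We check the remaining terms of $L\psi^2$, recalling that $\al\le1/m$ and that $\p=\ve\p_x$ on means.

The time derivative of the wall correction and the viscous terms lie in $h^{-C}S(g^{1/2}/m)^2$. By \eqref{bg} and \eqref{adv}, the terms containing $\bW$ lie in $\al h^{-C}S(g^{1/2})^2$. So do the interactions with $\bar\psi^0$. The interactions with $\tilde\psi^0$ have mean zero and lie in $h^{-C}S_0(g)^2$. Hence $\psi=\psi^1+\psi^2$ has the stated properties.
\end{proof}

\begin{proposition}\label{all}
If $P$ is a sufficiently large absolute constant, then for every $j$ there is $\psi\in\psi^0+\al^{1/4}\cX$ such that $\cN(\psi)\in h^j\cF$ modulo gradients.
\end{proposition}

\begin{proof}
All inclusions in $\cF$ below are modulo gradients.

\textit{Step 1. An approximate inverse of $L$.} Fix $\Lambda=h^{-C_1-1}$ and assume $P\ge C_1+1$. Given $F\in\cF$, take $\psi$ and $F'$ from Lemma \ref{outer}. Since $m\gtrsim\Lambda$ for $\zeta\ge\Lambda$,
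\[
\big(1-\chi_0(\zeta/\Lambda)\big)F'\in h\cF,\qquad F''=\chi_0(\zeta/\Lambda)F'\in h^{-C}S_\Lambda^2 .
\]
The pressure $-\al^2\int_\zeta^\infty F_2''$ removes $F_2''$, at the cost of an error in $\al h^{-C}\cF$. Apply Proposition \ref{inner} to $kF_1''$, and let $u$ be the resulting profile. We have $(1-e^{-Y})F_1''\in\al h^{-C}S_0(1)$. So \eqref{cons} gives $L\cE u-F''\in\al^{1/2}h^{-C}\cF$.

None of these exponents depends on $P$. Hence there is an absolute constant $C_2$ such that, for large $P$, the function $\psi'=\psi+\cE u$ satisfies
\begin{equation}\label{param}
\psi'\in h^{-C_2}\cX,\qquad L\psi'-F\in h\cF .
\end{equation}

\textit{Step 2. Iteration.} Enlarge $C_2$ so that it exceeds the exponents in \eqref{quad} and \eqref{cons}. Take $P\ge8C_2+2$ and put $j_0=P/2-C_2$. Then $\cN(\psi^0)\in h^{j_0}\cF$.

Suppose that $\psi-\psi^0\in h^{j_0-C_2}\cX$ and $\cN(\psi)\in h^j\cF$ for some $j\ge j_0$. By \eqref{param}, there is $\psi'\in h^{j-C_2}\cX$ with $\cN(\psi)+L\psi'\in h^{j+1}\cF$. By \eqref{quad}, the other terms of $\cN(\psi+\psi')$ lie in $h^{j+j_0-3C_2}\cF\subset h^{j+1}\cF$. The result follows by induction, since $j_0-C_2\ge P/4$.
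\end{proof}

\subsection{Back flow \eqref{back} and growth \eqref{nosat}}

\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1. The solution and the force.} Evaluate all functions at the phase \eqref{phase}. Each derivative in $(t,x,y)$ then costs at most a constant times $\nu^{-1}$. By Sobolev's inequality in $(\tau,\theta)$, every $F\in\cF$ satisfies
\begin{equation}\label{phys}
\|\p_t^iF(t)\|_{H^n(\Omega)}\le C_{in}\,\nu^{-i-n-C}e^{\gamma\tau}.
\end{equation}
Take $\psi$ from Proposition \ref{all}, put $\bw=J\psi$, and set
\[
\bu^\nu=\bU^\nu+\al\chi_1\bw,\qquad \chi_1(t)=1-\chi_0(t/\nu^{1/4}).
\]
This field is divergence free, vanishes on the wall, and equals $\bU^\nu$ at $t=0$. Moreover,
\[
\cN(\chi_1\psi)=\chi_1\cN(\psi)+(D\chi_1)\bw+(\chi_1^2-\chi_1)\,\bw\cdot\nabla\bw .
\]
The first term lies in $h^j\cF$ modulo gradients. The other two are supported in $t\le2\nu^{1/4}$, where $e^{\gamma\tau}\lesssim\nu^{\gamma C_N}$. Recall that $h=\nu^{1/(4+8P)}$. By \eqref{quad} and \eqref{phys}, we obtain \eqref{small} by taking $j$ and $C_N$ large.

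\textit{Step 2. The flow at time $T_\nu$.} Let $\tau=0$ and $x\in I$, so that $R=a$. For $0\le s\le1$, the difference $w_1-k^{-1}u^0$ and its $s$-derivative are $O(\al^{1/4}h^{-C})$. This is $O(h)$, after enlarging $P$ a last time. Proposition \ref{wave} and \eqref{ustar} now give
\[
w_1=\frac{2a}k\Big(\re\big[e^{i\theta}(1-e^{-\lambda s})\big]+o(1)\Big)
\]
in $C^1(0\le s\le1)$, uniformly in $x\in I$. We have $\al a=M\nu^{1/8}$ and $y=\sqrt\nu\,\al hs$. Therefore
\begin{gather*}
\|\bu^\nu(T_\nu)-\bU^\nu(T_\nu)\|_{L^\infty}\gtrsim M\nu^{1/8},\\
\sqrt\nu\,\p_yu_1^\nu(T_\nu,x,0)=\frac{2M}{kh^{1/2}}\Big(\cos\big(\theta-\tfrac\pi4\big)+o(1)\Big).
\end{gather*}
In the second formula, the contribution $O(1)$ of $\bU^\nu$ is absorbed in the error.

Put $\delta=\delta_0/(8+16P)$, so that $M=\nu^{-2\delta}$. The first bound gives \eqref{nosat}.

At $\tau=0$ the phase satisfies $\ve\theta_x=k+o(1)$ and $\ve\theta_{xx}=O(1)$. Integration by parts gives $\int_Ie^{in\theta}dx\to0$ for every $n\ne0$. So $\theta$ becomes equidistributed modulo $2\pi$. For each $\epsilon\in(0,1)$, the subset of $I$ on which $\pm\cos(\theta-\pi/4)\ge\epsilon$ thus has measure tending to $|I|\arccos(\epsilon)/\pi$. For small $\nu$, it is contained in the corresponding set in \eqref{back}. The two sets in \eqref{back} are disjoint, so letting $\epsilon\to0$ proves \eqref{back}.
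\end{proof}

\end{document}
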